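\documentclass[aps,prl,onecolumn]{revtex4-1}
\usepackage{amssymb,amsmath,bm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\bm{E}}
\newcommand{\one}{\mathbf{1}}
\begin{document}
\title{The Lower Critical Dimension for Charge Order in the Lattice Coulomb Glass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the lower critical dimension for charge order in the half-filled lattice Coulomb glass is exactly two. On an $L\times L$ lattice the staggered magnetization is $O((\ln L)^{-1/3})$ at every disorder strength $W>0$ and every temperature $T\ge0$. The charge-ordered phase reported in simulations, and the first-order transition out of it, therefore do not survive the thermodynamic limit. The ground state nevertheless remains a perfect checkerboard up to sizes $\exp(cW^{-4/3})$. In three dimensions we prove long-range charge order at weak disorder and low temperature. All results hold for the full, non-summable $1/r$ interaction.
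\end{abstract}
\maketitle

In a Coulomb glass (CG), electrons trapped by disorder repel each other through a $1/r$ potential. The model is best known for the soft gap in its density of states \cite{ES}. At half filling and weak disorder the electrons tend to occupy one sublattice, forming a charge-ordered phase (COP). Without disorder this pattern minimizes the energy \cite{BK}, and reflection positivity gives low-temperature order in the three-dimensional (3d) lattice Coulomb gas \cite{FILS}. With disorder, simulations in 3d find a COP whose critical behaviour resembles that of the random field Ising model (RFIM) \cite{GP}. We know of no proof that a COP exists, or fails to exist, at weak disorder in either two or three dimensions.

Our aim is to settle both cases. For the RFIM, Imry and Ma \cite{IM} compared the wall energy $L^{d-1}$ of a domain with its random field energy $L^{d/2}$. Order in 3d was proved in Refs.~\cite{Imbrie,BKu}, and later by a Peierls argument of Ding and Zhuang \cite{DZ}. In two dimensions (2d), Binder \cite{Binder} predicted that rough walls destroy order at a length $\exp(CW^{-2})$, and Aizenman and Wehr \cite{AW} proved that order is absent. Ding and Wirth \cite{DW} found the sharp length $\exp(\Theta(W^{-4/3}))$ using the monotonicity of the ferromagnet.

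For systems without monotonicity, Dario, Harel and Peled \cite{DHP} bounded the influence of boundary conditions by $(\ln\ln L)^{-1/4}$. They assume that a region interacts with its exterior through an energy bounded by its surface, in every configuration. This is false for the CG. Existing extensions of the Ding--Zhuang argument to long-range forces concern summable ferromagnetic couplings \cite{ABM,DHM}.

Work on the 2d CG has in fact pointed the other way. Bhandari and Malik \cite{BM} argued that a regular domain in the perfect checkerboard costs an energy of order $L^{d-1}$, inferred $d_c\ge2$, and reported a first-order transition out of a COP in annealed 2d samples. Finite-size scaling then placed this transition at $W_c=0.2253$ \cite{BMA}, and an ordered phase at positive temperature was also reported \cite{BMT}.

In this letter we establish the following. (i) The excess Coulomb energy of any configuration is exactly the field energy of a charge carried by its domain walls. (ii) In the disordered 2d equilibrium state, a rough domain of size $L$ can be inserted at mean cost $O(L)$. (iii) The 2d CG has no charge order for any $W>0$, so $W_c=0$. The bound decays as a power of $\ln L$ and uses no monotonicity. (iv) Finite 2d samples are perfectly ordered up to a length $\exp(cW^{-4/3})$. (v) The 3d CG has a COP at weak disorder.

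We work on a periodic lattice of even side $L\ge4$ with $N=L^d$ sites. The spins $s_x=2n_x-1=\pm1$ obey $\sum_xs_x=0$, and
\begin{equation}
H(s)=H_0(s)+\sum_xh_xs_x,\qquad H_0(s)=\frac12\sum_{x,y}J(x-y)s_xs_y .
\end{equation}
The $h_x$ are independent and uniform on $[-W,W]$, and $J(0)=0$ in lattice sums. This is four times the Hamiltonian of Ref.~\cite{BM}, with the same $W$. In 2d, $J$ may be the minimum-image potential used there, or the Ewald potential, with Fourier coefficients $2\pi/|k|$ for $k\ne0$ and zero mean. In 3d it is the Ewald potential, with coefficients $4\pi/|k|^2$.

Put $\eta_x=(-1)^{x_1+\dots+x_d}$, $\sigma_x=\eta_xs_x$, $m=N^{-1}\sum_x\sigma_x$ and $b=1+W+T$. We write $F(h)$ for the free energy, $\langle\cdot\rangle$ for the thermal average, and $\E$ for the average over all other randomness. The letters $c,C$ denote positive absolute constants. The precise forms of (iii), (iv) and (v) are
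\begin{align}
d=2:&\quad \E\langle|m|\rangle\le C\Big(\frac{b^4}{W^2\ln L}\Big)^{1/3}\quad\text{for all }W>0,\ T\ge0,\ L;\label{A}\\
d=2:&\quad \Pr(\text{the ground state is }\pm\eta)\to1\quad\text{as }L\to\infty\text{ with }W\le c(\ln L)^{-3/4};\label{B}\\
d=3:&\quad \inf_{L=4,8,16,\dots}\E\langle m^2\rangle\to1\quad\text{as }(W,T)\to(0,0).\label{C}
\end{align}
We prove \eqref{A} and \eqref{C} for $T>0$. The case $T=0$ follows by taking the limit at fixed $L$.

We need three properties of the 2d potentials. First, the continuum Fourier coefficients of $J$ are
\begin{equation}
2\pi(1-p_k)/|k|,\qquad |p_k|\le1/\pi\qquad(k\ne0).\label{pk}
\end{equation}
For the Ewald potential $p_k=0$. Extend the minimum-image potential to (torus)$\times\mathbb R$ as the inverse distance to the origin. Then $-\Delta J=4\pi(\delta_0-\nu)$, where $\nu$ is the law of the point $(z,z_3)$ at which an isotropic ray from the origin leaves $[-L/2,L/2]^2\times\mathbb R$. Hence $p_k=\int e^{-ik\cdot z-|k||z_3|}d\nu$. Here $|k|\ge2\pi/L$ and $|z_3|\ge Lt/2$, where $t$, the absolute sine of the elevation of the ray, is uniform on $[0,1]$. This gives \eqref{pk}.

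Second, the two potentials differ by $L^{-1}j(z/L)$, with $j$ smooth on $[-\frac12,\frac12]^2$ and even in each coordinate. Apart from the origin, the only singularities are thus kinks of size $O(L^{-2})$ at $O(L)$ sites. With $\nabla$ denoting lattice differences,
\begin{equation}
|\nabla J(z)|\le C(1+|z|)^{-2},\qquad\sum_z\big(|\nabla^2J(z)|+|z|\,|\nabla^3J(z)|\big)\le C.\label{reg}
\end{equation}

Third, averaging $J$ over the unit squares at $x$ and $y$ changes it by a kernel of bounded $\ell^1$ norm. By \eqref{pk}, the quadratic form $H_0(f)+C\sum_xf_x^2$ is therefore nonnegative on real $f$, and the lattice transform satisfies $c/|k|-C\le\hat J(k)\le C/|k|$ for $k\neq0$.

We now derive the domain energy (i), starting with the Ewald potential. The cell of a site is the unit cube centred on it in 3d, and (unit square)$\times\mathbb R$ in 2d, where $J$ is the Green function of (torus)$\times\mathbb R$. Let $\omega_x$ be the harmonic measure on the surface of the cell, seen from $x$. It is a probability measure of bounded density. By reflection, $\omega_x$ and $\omega_y$ have the same restriction $\omega_{xy}$ to the face shared by neighbours $x,y$. To a real neutral $f$ we assign the charge
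\[
\rho_f=\sum_xf_x\omega_x=\sum_{\langle xy\rangle}(f_x+f_y)\,\omega_{xy}.
\]
Thus $\rho_\eta=0$, and $\rho_s$ lives on the faces with $\sigma_x\ne\sigma_y$, which are the domain walls. This is a variant of Onsager's smearing of charges \cite{Onsager}, adapted to the nodal planes of the checkerboard potential (for which see also Ref.~\cite{Ionic}).

For $x\neq y$ the mean value property gives $\iint J\,d\omega_xd\omega_y=J(x-y)+\text{const}$, where the constant comes from the uniform background in 3d. Hence $\frac12\iint J\,d\rho_fd\rho_f$ differs from $H_0(f)$ by a multiple of $\sum f_x^2$, which is fixed by taking $f=\eta$. We obtain
\begin{equation}
H_0(f)-\frac{H_0(\eta)}N\sum_xf_x^2=2\pi\int|\bE|^2 .\label{wall}
\end{equation}
Here $\bE$ is the field of least $L^2$ norm such that $\int\psi\,d\rho_f=\int\bE\cdot\nabla\psi$ for all test functions $\psi$. Testing with a bump at the centre of a face shows that
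\begin{equation}
(f_x+f_y)^2\le C\int_{\text{cells of }x,y}|\bE|^2.\label{loc}
\end{equation}
In particular,
\begin{equation}
H_0(s)-H_0(\eta)\ge c\,\#\{\langle xy\rangle:\sigma_x\ne\sigma_y\}.\label{coer}
\end{equation}

The bound \eqref{coer} extends to the minimum-image potential for large $L$. Indeed, \eqref{wall} and \eqref{loc} say that $\hat J(k)-\hat J(k_*)\ge c|k-k_*|^2$ for $k\ne0$, where $k_*=(\pi,\pi)$. Summation by parts shows that the transform of $L^{-1}j(z/L)$ is $O(L^{-1}|k|^{-2})$. Taking two differences in each coordinate improves this to $O(L^{-3})$ for $|k-k_*|\le1$. These errors are negligible outside a small fixed neighbourhood of $k=0$, since $|k-k_*|\ge2\pi/L$ for $k\neq k_*$. Inside that neighbourhood we use $\hat J(k)\ge c/|k|-C$.

An upper bound on the cost of a domain in the disordered state requires screening. Let $d=2$ and $V_x=\sum_yJ(x-y)s_y$. We claim that, for nonrandom $\psi$ and $K$,
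\begin{equation}
\E\langle V_x^2\rangle\le Cb^2,\qquad
\E\Big\langle\Big|\sum_x\psi_xs_x\Big|\Big\rangle\le Cb\|\nabla\psi\|_1,\qquad
\E\Big\langle\Big|\sum_{x,y}K_{xy}s_xs_y\Big|\Big\rangle\le Cb^2\|\nabla_x\nabla_yK\|_1.\label{scr}
\end{equation}
Regard $s$ and $V$ as constant on unit squares, and let $\|\cdot\|$ be the root mean square over the torus. Let $U$ be the Ewald potential of this step function $s$, so that $U$ has zero mean and $(-\Delta)^{1/2}U=2\pi s$. The continuum convolution $J*s$ has average $V_x+O(1)$ on the square at $x$. By \eqref{pk}, $\|\nabla(J*s)\|\le C$ and $\|J*s-U\|\le\|U\|/\pi$. The Poincar\'e inequality on each square then gives $\|V-U\|\le C+\|U\|/\pi$.

If $s_x=1$ and $s_y=-1$, exchanging the two spins changes $H$ by $\Delta H=-2(V_x-V_y)+O(b)$. We have $\langle\one_{s_x=1,s_y=-1}e^{-\Delta H/T}\rangle\le1$, so Jensen's inequality gives $\langle\one_{s_x=1,s_y=-1}e^{(V_x-V_y)/b}\rangle\le C$. Define $\mu(s)$ and $Y(s)$ by
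\[
NY=\sum_{s_x=1}e^{(V_x-\mu)/b}=\sum_{s_y=-1}e^{-(V_y-\mu)/b}.
\]
Multiplying the two sums shows that $\langle Y^2\rangle\le C$. Moreover $\|(s(V-\mu))_+\|^2\le4b^2Y$.

Put $u=U-\mu$. Since $(-\Delta)^{1/2}$ generates a symmetric Markov semigroup and $u|u|$ increases with $u$, we have $\int s\,u|u|\ge0$ (the Stroock--Varopoulos argument \cite{Var}). The identity $u^2=2(su)_+^2-su|u|$ now yields
\[
\|U\|\le\|u\|\le\sqrt2\,\|(su)_+\|\le\sqrt2\,\big(2b\sqrt Y+C+\|U\|/\pi\big).
\]
As $\sqrt2<\pi$, both $\langle\|U\|^2\rangle$ and $\langle\|V\|^2\rangle$ are at most $Cb^2$. The lattice bond field $D=\nabla(-\Delta_{\rm lat})^{-1}s$ satisfies $\sum\psi s=\sum D\cdot\nabla\psi$, and $\|D\|\le C\|U\|$ by Parseval's identity. Translation invariance gives $\E\langle V_x^2\rangle\le Cb^2$ at each site and $\E\langle D_e^2\rangle\le Cb^2$ on each bond. Summation by parts proves \eqref{scr}.

We now construct the rough domain of (ii). Let $n=1+\lfloor\log_2L\rfloor$. Attach a standard normal variable $\xi_I$ to each dyadic interval $I$ of integers of length $1,2,\dots,2^{n-1}$, and let $\zeta$ be uniform on $[0,1)$. All of these are independent of each other and of $h$. For the rows $1\le y\le L/2$ define
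\begin{equation}
\alpha(y)=n^{-1/2}\sum_{I\ni y}\xi_I,\qquad\gamma(y)=\lfloor\zeta+\alpha(1)+\dots+\alpha(y)\rfloor.\label{curve}
\end{equation}
Each slope $\alpha(y)$ has variance one. The domain $P$ consists of the sites in these rows with $\gamma(x_2)<x_1\le\gamma(x_2)+L/2$, modulo $L$. Let $Q$ be the set of right ends of its rows. The permutation $\tau$ moves each site of $P\setminus Q$ one step to the right, sends each site of $Q$ to the left end of its row, and fixes all other sites. It conserves charge and reverses the staggered order in $P$. Statement (ii) is
\begin{equation}
\E\langle H_0(\tau s)-H_0(s)\rangle\le Cb^2L.\label{cost}
\end{equation}

To prove it, let $\partial P$ be the set of sites within distance two of both $P$ and its complement, and let $\Xi=\sum_{x,y\in\partial P}(1+|x-y|)^{-2}\ge|\partial P|$. Apart from $O(1)$ rows at the top and bottom, the number of sites of $\partial P$ in a row has bounded second moment. Hence $\E\Xi\le CL$. With $\Theta$ the unit shift to the right, write
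\[
\tau s=w+v,\qquad w=s\one_{P^c}+\Theta(s\one_P),\qquad v=(\Theta^{1-L/2}-\Theta)(s\one_Q).
\]
Putting $G(z)=J(z+e_1)-J(z)$, we find
\[
H_0(\tau s)-H_0(s)=\sum_{x\in P,\,y\notin P}G(x-y)s_xs_y+\sum_yv_y\Big[V_y+\sum_{x\in P}G(x-y)s_x\Big]+H_0(v).
\]

We apply \eqref{scr} at fixed $\gamma$. In the first sum, two, one or none of the differences fall on $G$, and the others fall on the indicators of $P$ and $P^c$. At most $C|z||\partial P|$ pairs have $x-y=z$, so by \eqref{reg} these cases contribute $C|\partial P|$, $C|\partial P|$ and $C\Xi$ to the norm. In the second sum $v$ is bounded and supported in $\partial P$, so \eqref{scr} and \eqref{reg} bound its mean by $Cb\,\Xi$.

For the last term, positivity of $H_0(f)+C\sum f_x^2$ gives $H_0(v)\le4H_0(s\one_Q)+CL$. Averaging over $\gamma$,
\[
\E\langle H_0(s\one_Q)\rangle=\sum_{y=1}^{L/2}\E\Big\langle s_0\sum_z\psi^y_zs_z\Big\rangle,\qquad
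\psi^y_z=J(z)\Pr[\gamma(y+z_2)-\gamma(y)\equiv z_1]\,\one_{1\le z_2\le L/2-y}.
\]
The increment of $\gamma$ over $i$ rows has the law of $\lfloor\zeta+a_iX\rfloor$, with $X$ standard normal, $a_i\ge\sqrt i$ and $|a_{i+1}-a_i|\le1$. This law changes by $O(i^{-1/2})$ in total variation under a unit shift, or under $i\to i+1$. Thus $\|\nabla\psi^y\|_1\le C\sum_ii^{-3/2}\le C$, and \eqref{scr} completes the proof of \eqref{cost}.

We turn to the absence of order in 2d. The plan is to add a small field that favours the new domain by much more than $L$, but is statistically hidden in the disorder. The hiding step adapts unpredictable paths \cite{BPP} and their use in detection problems \cite{ACHZ}. Let $\delta=(b^4/W^2\ln L)^{1/3}$. We may assume $\delta\le1/4$, since otherwise \eqref{A} is trivial. Put $\epsilon^2=c_0\delta/\ln L$ with $c_0$ a small constant, so that $\epsilon<\delta$. Define
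\[
\varphi_x=\frac\epsilon L\cot\frac{\pi(x_1-\gamma(x_2)-\frac12)}L\quad\text{for }1\le x_2\le L/2,
\]
and $\varphi_x=0$ in the other rows. Then $|\varphi_x|\le\epsilon$, and $\varphi_x>0$ exactly on $P$. The norm $\|\varphi\|_1$ is nonrandom and at least $c\,\epsilon L\ln L$.

Let $\gamma'$ be an independent copy of $\gamma$, and let $\mathcal N$ count the rows in which $\gamma\equiv\gamma'$ modulo $L$. The sum of $\cot^2$ along a row is $L(L-1)$. The identity $\cot p\cot q=\cot(q-p)(\cot p-\cot q)-1$ shows that the sum of products of two differently centred cotangents is $-L$. Therefore
\begin{equation}
\sum_x\varphi_x\varphi'_x=\epsilon^2(\mathcal N-\tfrac12).\label{ov}
\end{equation}

The curve \eqref{curve} was chosen so that
\begin{equation}
\E\binom{\mathcal N}k\le(Cn)^k,\qquad\text{and hence}\qquad\E\,e^{c\mathcal N/\ln L}\le2.\label{meet}
\end{equation}
To see this, fix meeting rows $y_1<\dots<y_k$ and put $y_0=0$. The gap $I_i=(y_{i-1},y_i]$ has length $\ell_i$, and $X_i=\sum_{y\in I_i}(\alpha-\alpha')(y)$ must lie within $4$ of $L\mathbb Z$. Reveal the $X_i$ in order of decreasing length, breaking ties from left to right. Among the nearest previously revealed gaps on the two sides of $I_i$, call the one revealed later its parent, and let $\ell_i^*$ be the length of the parent. For the first gap put $\ell^*_i=L$. We claim that the conditional variance of $X_i$ is at least
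\begin{equation}
c\,n^{-1}\ell_i^2\,[1+\ln(\ell_i^*/\ell_i)].\label{var}
\end{equation}

Choose a dyadic interval in $I_i$ of length at least $\ell_i/4$. Add one to $\xi_I$ for this interval and for all its dyadic ancestors of length at most $\ell^*_i$. The number $r$ of these intervals is at least $1+\lfloor\log_2(\ell_i^*/\ell_i)\rfloor$, and $X_i$ increases by at least $r\ell_i/(4\sqrt n)$. Of the revealed variables only the two nearest can change, each by at most $2\ell_i^*/\sqrt n$. Each change is cancelled by altering one $\xi_I$ inside the corresponding gap by at most $8$. The resulting displacement of $\xi$ fixes all revealed variables and has squared norm at most $r+128$. The component of $\xi$ along it is independent of those variables, which proves \eqref{var}.

A normal variable of standard deviation $a\le L$ lies within $4$ of $L\mathbb Z$ with probability at most $C/a$. The probability of meeting in all $k$ rows is thus at most
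\[
\prod_iC\sqrt n\,\ell_i^{-1}[1+\ln(\ell_i^*/\ell_i)]^{-1/2}.
\]
The parent relation is a binary tree with its nodes in left-to-right order, and there are at most $4^k$ such trees. For each tree, sum over the lengths from the leaves to the root, using $\sum_{\ell\le\ell^*}\ell^{-1}[1+\ln(\ell^*/\ell)]^{-1/2}\le C\sqrt n$. This gives the first part of \eqref{meet}. The second follows by expanding $(1+t)^{\mathcal N}$ with $t=1/(2Cn)$.

We next add $\varphi$ to the disorder without leaving $[-W,W]$. Let $\lambda(g)=\delta^{-1}\operatorname{sgn}(g)\one_{|g|>1-\delta}$. For $|t|\le\epsilon$, let $\Phi_t$ be the increasing map of $[-1,1]$ that carries the uniform density to $\frac12(1+t\lambda)$. Then $\Phi_t(g)-g$ lies between $0$ and $t$, and equals $t$ when $|g|\le1-2\delta$. Given $\gamma$, the variables $g_x=\eta_x(\tau h)_x/W$ are independent and uniform. For $\iota\in\{0,\pm1\}$ set
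\[
h^\iota_x=W\eta_x\Phi_{\iota\varphi_x}(g_x).
\]
The law of $h^\iota$ has a density with respect to that of $h$, namely the average over $\gamma$ of $\prod_x(1+\iota\varphi_x\lambda(\eta_xh_x/W))$. By \eqref{ov} and \eqref{meet}, for small $c_0$ the second moment of this density is
\[
\E\prod_x(1+\iota^2\varphi_x\varphi_x'/\delta)\le\E\,e^{\epsilon^2\mathcal N/\delta}\le2.
\]
Since $|\partial F/\partial h_x|\le1$, the Efron--Stein inequality gives $\operatorname{Var}F\le CW^2L^2$. By the Cauchy--Schwarz inequality,
\begin{equation}
\E\,|F(h^\iota)-\E F(h)|\le CWL.\label{typ}
\end{equation}

On the other hand, charge order would make $F(h^\iota)$ atypically low. Condition the Gibbs measure of $h$ on $\operatorname{sgn}m=\iota$, an event of thermal probability $p_\iota$, and use its image under $\tau$ as a trial state for $h^\iota$. Weighting the three variational bounds by $p_\iota$ gives
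\begin{equation}
\sum_\iota p_\iota F(h^\iota)\le F(h)+T\ln3+\langle H_0(\tau s)-H_0(s)\rangle+\Big\langle\sum_x(h^{\operatorname{sgn}m}-\tau h)_x(\tau s)_x\Big\rangle.\label{trial}
\end{equation}
Replacing $(h^\iota-\tau h)_x$ by $W\eta_x\iota\varphi_x$ causes a mean error of at most $2\delta W\|\varphi\|_1$. Next, $\eta_x(\tau s)_x$ equals $\sigma_x$ outside $P$, and equals $-\sigma_{x-e_1}$ in $P$ except at the $L/2$ left ends. Translation invariance gives $\E\langle\sigma_x\operatorname{sgn}m\rangle=\E\langle|m|\rangle$ for every $x$. As $\gamma$ is independent of $h$, the mean of the last term in \eqref{trial} is at most $-W\|\varphi\|_1(\E\langle|m|\rangle-2\delta)+W\epsilon L$. Inserting \eqref{cost} and \eqref{typ}, we find
\[
\E\langle|m|\rangle\le2\delta+\frac{Cb^2L}{W\|\varphi\|_1}\le2\delta+\frac{Cb^2}{W\sqrt{\delta\ln L}}\le C\delta.
\]
This proves \eqref{A}.

The persistence of order in finite samples follows from \eqref{coer} and the following result of Ref.~\cite{DW}, which traces it to Leighton, Shor and Talagrand. For independent standard normal variables $X_x$, the maximum of $\sum_{x\in A}X_x/|\partial A|$ over connected sets $A\subset[-L,L]^2$ containing the origin has mean at most $C(\ln L)^{3/4}$. Here $|\partial A|$ counts boundary bonds. The contraction principle extends the bound to uniform variables on $[-1,1]$. The maximum is a $1$-Lipschitz function of the variables, so concentration permits a union bound over the $L^2$ origins and both signs, at an additive cost $C\sqrt{\ln L}$.

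For $|A|\le N/2$, cutting the torus open increases $|\partial A|$ by at most a constant factor. Splitting $A$ into components, we conclude that with probability tending to one
\[
\Big|\sum_{x\in A}\eta_xh_x\Big|\le CW(\ln L)^{3/4}|\partial A|\qquad\text{for all }|A|\le N/2.
\]
Any $s$ differs from one of the two checkerboards on such a set $A$. By \eqref{coer}, its energy exceeds that of this checkerboard by at least $[c-CW(\ln L)^{3/4}]\,|\partial A|$. This proves \eqref{B}.

We now take $d=3$. The obstacle to a Peierls argument is that reversing a domain also reverses every charge inside it. We use \eqref{wall} to cut the electric field near the wall, and terminate the cut flux on a few new defects. This is in the spirit of screening constructions for continuum Coulomb gases \cite{Serfaty}.

Divide the torus into cubic blocks of side $R$, a large power of two fixed below, and assume for now that $M=L/R\ge32$. Let $e(X)$ be the integral of $|\bE|^2$ over the cells of $X$. A block is \emph{bad} if $e(B)>\theta=R^{16/15}$, and \emph{good} otherwise. Its \emph{phase} is the majority sign of $\sigma$ in it, with ties counted as positive. By \eqref{loc} and the isoperimetric inequality in a box, a good block has at most $C\theta^{3/2}=CR^{8/5}$ minority sites. For the same reason, good blocks sharing a face have the same phase when $R$ is large. Blocks are neighbours if they touch. For a set $\Gamma$ of blocks, $\Gamma^+$ is $\Gamma$ together with its neighbours, and $\partial\Gamma=\Gamma^+\setminus\Gamma$.

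Suppose that $\Gamma$ is connected and that all blocks of $\partial\Gamma$ are good. Let $\kappa=\pm1$ be a function on blocks which equals the phase on $\Gamma^+$ and changes sign only across faces of blocks of $\Gamma$. We claim that there is a neutral configuration $s'$, equal to $\kappa s$ outside $\Gamma^+$, with
\begin{equation}
\frac{H_0(s')-H_0(s)}{2\pi}\le-e(\Gamma)+C_1\big[e(\partial\Gamma)+R|\Gamma|\big].\label{surg}
\end{equation}
Here $|\Gamma|$ counts blocks, and $C_1\ge1$ does not depend on $R$.

For $B\in\Gamma$ put $e_B=e(B^+\setminus\Gamma)\le27\theta$. Enlarge $B$ on every side by an integer $t_B\in[R/4,R/2]$. Let the shell $S_B$ consist of the cells outside $\Gamma$ within distance three of the surface of the enlarged cube. Averaging over $t_B$ shows that we can choose it so that $e(S_B)\le Ce_B/R$ and $S_B$ has at most $CR^{3/5}$ minority sites. Let $\Omega$ be the union of the enlarged cubes. Set $s''=\eta$ in $\Omega$ and $s''=\kappa s$ elsewhere.

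The function $\chi=\kappa\min(1,\operatorname{dist}(\cdot,\Omega))$ is Lipschitz. Testing $\rho_s$ against $\chi\psi$ gives
\[
\int\psi\,d\rho_{s''}=\int\chi\bE\cdot\nabla\psi+\int\psi\,dr,\qquad r=(\bE\cdot\nabla\chi)\,dz+\rho_{s''}-\chi\rho_s.
\]
The residual charge $r$ vanishes in the interior of $\Omega$ and at distance greater than one from $\Omega$. Its surface part lives on faces of minority sites. We can therefore write $r=\sum_{B\in\Gamma}r_B$, where $|r_B|\le|\bE|\one_{S_B}dz+4\sum\omega_x$ and the last sum runs over the minority sites of $S_B$.

Let $\mathcal I(r)=\iint|z-z'|^{-1}d|r|(z)\,d|r|(z')$. Since $\sup_z\int_{S_B}|z-z'|^{-1}dz'\le CR$, the volume part of $r_B$ contributes at most $CR\,e(S_B)$ to $\mathcal I$. A set of $k$ minority sites contributes at most $Ck^{5/3}$. Hence $r_B$ and its total charge $q_B$ satisfy
\[
\mathcal I(r_B)\le C(e_B+R),\qquad q_B^2\le CR\,\mathcal I(r_B)\le CR(e_B+R).
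\]

Taking $\psi=1$ shows that $\sum_Bq_B=\sum_xs''_x$ is an even integer. Working from the leaves of a rooted spanning tree of $\Gamma$, choose integers $k_B$ so that the sum of $q_B+2k_B$ over each block and its descendants lies in $[-1,1]$. The sum over all of $\Gamma$ is then zero. Add the charge $2k_B$ to $B$ by flipping $|k_B|\ll R^3$ spins of the appropriate sublattice. If their positions are uniformly random, the mean of $\mathcal I$ for these defects is at most $C(|k_B|+k_B^2/R)\le C(e_B+R)$. Fix positions for which this bound holds. This defines the neutral configuration $s'$. Let $r'_B$ be $r_B$ together with the charge of the defects in $B$.

Let $\psi_B$ be the mean of $\psi$ on $B$. The Coulomb energy is the dual of the Dirichlet norm, so a cutoff and the Poincar\'e inequality in $B^+$ give
\[
\Big|\int(\psi-\psi_B)\,dr'_B\Big|\le C\,\mathcal I(r_B')^{1/2}\|\nabla\psi\|_{L^2(B^+)}.
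\]
What remains is $\sum_B(q_B+2k_B)\psi_B$. Summing by parts on the tree bounds it by the sum over tree edges of $|\psi_B-\psi_{B'}|\le CR^{-1/2}\|\nabla\psi\|_{L^2(B^+)}$. By the Cauchy--Schwarz inequality and the Riesz representation theorem, there is a field $\bE_1$ supported in $\Gamma^+$ with
\[
\sum_B\int\psi\,dr_B'=\int\bE_1\cdot\nabla\psi,\qquad\int|\bE_1|^2\le C[e(\partial\Gamma)+R|\Gamma|].
\]
Thus $\chi\bE+\bE_1$ is a trial field for $s'$ in \eqref{wall}. Since $|\chi|\le1$ and $\chi=0$ on $\Gamma$, the bound \eqref{surg} follows.

We next choose $\Gamma$ so that \eqref{surg} is a gain. A \emph{contour} is a connected component of the set of faces between blocks of opposite phase. Each such face belongs to a bad block. A contour is \emph{large} if it has at least $M/10$ faces. A smaller contour cannot wind round the torus, so it encloses a set of blocks. Fix a block $B_0$, and let $\mathcal E(B_0)$ be the event that a large contour exists or a small contour encloses $B_0$.

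On this event, take the blocks along all large contours or, if there are none, along one contour enclosing $B_0$. Join each chosen contour to $B_0$ by a shortest path. Then \emph{close} the set, by adding every bad block linked to it through bad blocks. The result $\Gamma_0$ is connected, and at least a fixed fraction of its blocks is bad.

As long as $e(\partial\Gamma_i)>e(\Gamma_i)/(4C_1)$, let $\Gamma_{i+1}$ be the closure of $\Gamma_i^+$. The torus is finite, so this stops at some $\Gamma=\Gamma_l$, and all blocks of $\partial\Gamma$ are good. Put $n_0=|\Gamma_0|$, and let $n_i$ count the bad blocks added by closure at step $i$. Then
\[
e(\Gamma)\ge c\,\theta\sum_in_i\Big(1+\frac1{4C_1}\Big)^{l-i},\qquad|\Gamma|\le\sum_in_i\,[2(l-i)+1]^3.
\]
Hence $e(\Gamma)\ge c_1\theta|\Gamma|$, with $c_1$ independent of $R$. We now fix $R$ so large that $c_1\theta\ge4C_1R$.

It remains to find $\kappa$. Because $\partial\Gamma$ is good, a contour with one face on a block of $\Gamma$ has all its faces on blocks of $\Gamma$. Every other contour is small and has no face between two blocks of $\Gamma^+$. Start from the phase function and reverse it inside each of these other contours in turn. Up to a global sign, the result has the properties required of $\kappa$. The right side of \eqref{surg} is at most $-e(\Gamma)/2$, so
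\begin{equation}
H_0(s')\le H_0(s)-4|\Gamma|.\label{pei}
\end{equation}

To include the disorder we follow Ding and Zhuang \cite{DZ} and reverse the fields together with the spins. Let $A=\{\kappa=-1\}$, and let $h^A$ be $h$ reversed on $A$. We need the following bound to hold with probability tending to one as $W\to0$, uniformly in $L$:
\begin{equation}
|F(h^A)-F(h)|\le|\Gamma|.\label{chain}
\end{equation}
It must hold for all connected $\Gamma\ni B_0$ and all $A$ whose boundary faces lie on blocks of $\Gamma$. We use the coarse graining of Ref.~\cite{FFS}, and give the steps because $A$ need not be connected. From here on $n=|\Gamma|$, and lengths and volumes are measured in blocks.

Given the fields outside $A\triangle A'$, the difference $F(h^A)-F(h^{A'})$ is odd in the remaining fields. By the bounded differences inequality, its modulus exceeds $t$ with probability at most $2\exp[-t^2/(8W^2R^3|A\triangle A'|)]$.

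Let $A_k$ be the union of the dyadic cubes of side $2^k$ that are at least half covered by $A$. Since $A$ has at most $6n$ boundary faces, isoperimetry gives $|A_k\triangle A_{k+1}|\le C2^kn$. Also, the two cubes at each boundary face of $A_k$ contain at least $c4^k$ boundary faces of $A$. Thus $A_k$ has at most $Cn4^{-k}$ coarse boundary faces, all within $C2^k$ of $\Gamma$. List them along a tour of a spanning tree of $\Gamma$ from $B_0$. The successive displacements, in units of $2^k$, have total length at most $Cn$. Counting such lists leaves at most $\exp[C(k+1)n4^{-k}]$ possibilities for the pair $(A_k,A_{k+1})$, as long as $4^k\le Cn$.

Once $4^k>Cn$ or $2^k=M$, the set $A_k$ is empty or the whole torus, and $F(h^{A_k})=F(h)$ by particle-hole symmetry. Allow the step from $A_k$ to $A_{k+1}$ a change $t_k=n2^{-k/4}/10$, so that $\sum_kt_k\le n$. For small $W$, the probability that \eqref{chain} fails is at most
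\[
\sum_n\sum_{4^k\le Cn}2\exp\Big[C(k+1)n4^{-k}-\frac{c\,n2^{-3k/2}}{W^2R^3}\Big]\le\sum_nCn\exp\Big[-\frac{c\,n^{1/4}}{W^2R^3}\Big],
\]
which tends to zero with $W$.

Now assume \eqref{chain} and $54WR^3\le1$. The field terms of $(s,h)$ and $(s',h^A)$ agree outside $\Gamma^+$. By \eqref{pei}, the energy of $s'$ in the field $h^A$ is therefore at most $H(s)-3n$. There are at most $C^n$ pairs $(\Gamma,\kappa)$ with $|\Gamma|=n$. For each pair, at most $2^{27R^3n}$ configurations $s$ lead to the same $s'$. The ratio of the two partition functions is at most $e^{n/T}$. Hence
\[
\langle\one_{\mathcal E(B_0)}\rangle\le\sum_{n\ge1}C^n\,2^{27R^3n}e^{-2n/T},
\]
and $\E\langle\one_{\mathcal E(B_0)}\rangle\to0$ as $W,T\to0$, uniformly in $L$. Outside $\mathcal E(B)\cup\mathcal E(B')$, the blocks $B$ and $B'$ have the same phase.

Finally, $\langle H\rangle-TN\ln2\le F\le H(\eta)$. By \eqref{coer} and translation invariance, a given bond has $\sigma_x\ne\sigma_y$ with probability at most $C(W+T)$. So a given block is perfectly ordered with probability tending to one. It follows that $\E\langle\sigma_x\sigma_y\rangle\to1$ uniformly in $x$, $y$ and $L$. The bond estimate alone covers the finitely many sizes $L<32R$. This proves \eqref{C}.

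\textit{Conclusions -} Charge order in the lattice CG survives weak disorder in three dimensions and is destroyed by any disorder in two. At $T=0$ and small $W$, the size $L_b$ beyond which $\E|m|<1/2$ in 2d satisfies
\[
cW^{-4/3}\le\ln L_b\le CW^{-2}.
\]
The transition of Refs.~\cite{BM,BMA} is therefore a finite-size crossover, whose position drifts to zero as an inverse power of $\ln L$. The Coulomb law enters the proof of \eqref{A} only through \eqref{cost}, so the same rate holds for every translation-invariant interaction of finite range.

We have not determined the exact exponent of $L_b$, nor the critical behaviour in 3d. The published thresholds $0.35$, $0.30$, $0.275$ and $0.265$ for $L=16$, $32$, $48$ and $64$ \cite{BMA} give $W(\ln L)^{3/4}\approx0.75$, $0.76$, $0.76$ and $0.77$. This suggests, but does not prove, that \eqref{B} is sharp, as it is for the RFIM.

\end{document}
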